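\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[body={15cm,21.5cm},centering]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\ba}{\mathbf a}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\po}{\partial\Omega}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\begin{document}
\title{Stochastic homogenization and harmonic measures: a sharp dichotomy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
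The Dahlberg-Kenig-Pipher (DKP) condition asks the coefficients of an elliptic operator to oscillate little near the boundary. David, Gloria, Qi and Mayboroda showed in the half-space that very fast periodic oscillations can be harmless too. We find the exact threshold for a class of Gaussian random media.

Suppose that at distance $t$ from the boundary the medium has amplitude $\eta(t)$ and correlation length $\e(t)t$. In a bounded uniform domain of $\R^d$ with Ahlfors regular boundary, the elliptic measure is almost surely $A_\infty$ if and only if the boundary is uniformly rectifiable and $\int_0\eta^2\e^d\,\frac{dt}t<\infty$. If the integral diverges, the elliptic measure is almost surely singular. For scale-invariant media in chord-arc domains, its dimension drops by an amount comparable to $\eta^2\e^d$. A main step is a Kenig-Pipher theorem for the expected elliptic measure, in which only the law of the coefficients satisfies a DKP condition.
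\end{abstract}

\maketitle

\section{Introduction}

\subsection{History and motivation}

This article concerns the elliptic measure $\omega$ of $-\nabla\cdot A\nabla$ in a domain $\Omega\subset\R^d$, $d=N+1\ge2$. All coefficient fields are measurable and symmetric, with $\lambda\Id\le A\le\lambda^{-1}\Id$. We write $\delta(X)=\dist(X,\po)$, $\Delta(x,r)=B(x,r)\cap\po$ for $x\in\po$, and $\sigma=\mathcal H^N|_{\po}$. A domain is \emph{uniform} if it has interior corkscrew points $X_\Delta$ and Harnack chains. It is \emph{chord-arc} if it also has exterior corkscrew points and an Ahlfors regular boundary. See \cite{AHMNT,AHMT} for these notions, for uniform rectifiability, and for the capacity density condition.

\begin{definition}
Let $\mu,\nu$ be doubling measures on $\po$. We write $\nu\in A_\infty(\mu)$ if there is $c>0$ such that $\nu(E)\ge c\,\nu(\Delta)$ whenever $E\subset\Delta$ and $\mu(E)\ge(1-c)\mu(\Delta)$.
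\end{definition}

This is an equivalence relation, and it implies mutual absolute continuity with a reverse H\"older inequality \cite{ST}. The property $\omega\in A_\infty(\sigma)$ amounts to solvability of the Dirichlet problem in some $L^p$ with $p<\infty$. For slowly varying coefficients it is completely understood.

\begin{proposition}[\cite{KP,DJ,HMMTZ}]\label{p:KP}
Let $d\ge3$ and let $\Omega$ be uniform with Ahlfors regular boundary. Assume the DKP condition: $\delta|\nabla A|$ is bounded and $\delta|\nabla A|^2dX$ is a Carleson measure. Then $\omega\in A_\infty(\sigma)$ if and only if $\po$ is uniformly rectifiable.
\end{proposition}

If $\delta|\nabla A|$ has size $\eta(t)$ at distance $t$ from the boundary, the DKP condition reads $\int_0\eta^2\frac{dt}t<\infty$. No weaker bound on the size of the oscillations suffices \cite{CFK,MM,FKP}.

David, Gloria, Qi and Mayboroda \cite{DGQM} proposed to use the frequency of the oscillations instead. In the half-space, they take $A$ periodic on each Whitney cube, with period $\e(t)t$. They prove that Carleson measure estimates pass from the homogenized operator to $A$ if $\e(t)\lesssim t^{\alpha}$, where $\alpha=1$ in the most favourable case. Their work raises three questions. How much separation of scales is really needed? What happens in rough domains? What happens in the scale-invariant case of constant $\e$, which they single out as natural, and for which they note an obstruction to building correctors?

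We answer the three questions for random media. Other uses of homogenization in boundary value problems \cite{KS,SZ} involve one microscopic scale, below which the coefficients are smooth or the estimate is not claimed. Deterministic examples of dimension drop, for operators with drifts, appear in \cite{MP}.

\subsection{Stochastic homogenization}\label{s:hom}

Let $\xi$ be a white noise on $\R^d$. Fix $\psi\in C_c^\infty(B(0,1))$ with $\psi\ge0$ and $\int\psi^2=1$. Fix a $C^1$ map $\ba$ from $\R$ to symmetric matrices such that $\lambda\Id\le\ba\le\lambda^{-1}\Id$, and $\ba'$ is bounded and positive definite at each point. An example is $\ba(z)=(2+\tanh z)\Id$. For constants $\eta,\ell$, the field
\begin{equation}\label{e:stat}
X\mapsto\ba\Big(\eta\int\ell^{-d/2}\psi\big(\tfrac{Y-X}{\ell}\big)\,\xi(dY)\Big)
\end{equation}
is stationary, with range of dependence $2\ell$. As $\ell\to0$, it H-converges in probability to a constant matrix \cite{JKO}. We need one quantitative result, the large-scale Lipschitz estimate of \cite{AS,GNO}; see \cite[Theorem~3.3]{AKM}.

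\begin{proposition}\label{p:lip}
For each $Y$ there is a random radius $r_*\ge2\ell$, with $\E(r_*/\ell)^n\le C_n$ for all $n$, such that every solution $v$ in $B(Y,R)$ for the field \eqref{e:stat} satisfies
\[
\fint_{B(Y,r)}|\nabla v|^2\le C\fint_{B(Y,R)}|\nabla v|^2\qquad\text{for } r_*\le r\le R.
\]
The constants depend only on $d$ and $\lambda$.
\end{proposition}

We now let $\eta$ and $\ell$ depend on the distance to the boundary. Let $D$ be a Lipschitz function comparable to $\delta$. Let $\eta:(0,\infty)\to(0,1]$ and $\e:(0,\infty)\to(0,\e_0]$ be $C^1$ functions with
\begin{equation}\label{e:mono}
0\le t\eta'(t)\le\Lambda\eta(t),\qquad 0\le t\e'(t)\le\Lambda\e(t).
\end{equation}
Here $\Lambda$ is arbitrary, and $\e_0$ is a small constant that depends only on $\Omega$, $D$ and $\Lambda$. Set $\ell(X)=\e(D(X))D(X)$ and
\begin{equation}\label{e:model}
A=\ba(g),\qquad g(X)=\int K(X,Y)\,\xi(dY),\qquad K(X,Y)=\frac{\eta(D(X))}{\ell(X)^{d/2}}\,\psi\Big(\frac{Y-X}{\ell(X)}\Big).
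\end{equation}
A Whitney cube at distance $t$ contains about $\e(t)^{-d}$ independent cells. The average of $g$ on it has variance comparable to $s(t)$, where we define
\[
s(t):=\eta(t)^2\e(t)^d,\qquad \Sigma(r):=\int_r^1s(t)\,\frac{dt}t .
\]
Constants $c,C$, and those implicit in $\lesssim$ and $\approx$, are deterministic. They may depend on $\Omega,D,\Lambda,\ba,\psi$ and the pole, but not otherwise on $\eta$ and $\e$.

\subsection{Main results: a dichotomy for elliptic measure}

When $\po$ is Ahlfors regular we use the regularized distance of \cite{DFM},
\begin{equation}\label{e:D}
D(X)=\Big(\int_{\po}|X-y|^{-d}\,d\sigma(y)\Big)^{-1}.
\end{equation}

\begin{theorem}\label{t:main}
Let $\Omega\subset\R^d$, $d\ge2$, be a bounded uniform domain with Ahlfors regular boundary. Let $A$ be given by \eqref{e:model} and \eqref{e:D}.
\begin{enumerate}
\item[(i)] If $\po$ is uniformly rectifiable and
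\begin{equation}\label{e:crit}
\int_0^1\eta(t)^2\e(t)^d\,\frac{dt}t<\infty,
\end{equation}
then almost surely $\omega\in A_\infty(\sigma)$. In all other cases, almost surely $\omega\notin A_\infty(\sigma)$.
\item[(ii)] If \eqref{e:crit} fails, then almost surely $\omega\perp\sigma$.
\item[(iii)] If $\po$ is uniformly rectifiable and $\eta,\e$ are constant, then almost surely, for $\omega$-almost every $x$,
\[
N-C\eta^2\e^d\le\liminf_{r\to0}\frac{\log\omega(\Delta(x,r))}{\log r}\le\limsup_{r\to0}\frac{\log\omega(\Delta(x,r))}{\log r}\le N-c\,\eta^2\e^d .
\]
\end{enumerate}
\end{theorem}

As an example, take $\eta=1$ and $\e(t)=\e_0(\log(e+1/t))^{-\gamma}$ in a chord-arc domain. The coefficients have oscillations of order one at all scales. The elliptic measure is $A_\infty$ if $\gamma>1/d$, and singular if $\gamma\le1/d$. So a logarithmic separation of scales is enough.

We compare $\omega$ with its expectation $\mu=\E\omega$, and then $\mu$ with $\sigma$. The first comparison needs no surface measure, and it covers fractal boundaries.

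\begin{theorem}\label{t:dich}
Let $\Omega$ be a bounded uniform domain with the capacity density condition. Let $A$ be given by \eqref{e:model}, and set $M(\Delta)=\omega(\Delta)/\mu(\Delta)$. For every surface ball $\Delta$ of radius $r\le1$,
\begin{equation}\label{e:mom}
\E\big[M(\Delta)^2+M(\Delta)^{-2}\big]\le Ce^{C\Sigma(r)},\qquad \E\big[M(\Delta)^{1/2}\big]\le Ce^{-c\Sigma(r)}.
\end{equation}
If \eqref{e:crit} holds, then almost surely $\omega\in A_\infty(\mu)$. Otherwise, for each fixed finite measure $\nu$, almost surely $\omega\perp\nu$.
\end{theorem}

The second comparison uses neither homogenization nor Gaussianity. We state it in $\R^d_+=\{X=(x,t):t>0\}$. For a dyadic cube $Q\subset\R^N$ of side $r_Q$ and a function $\alpha\ge0$, let $\alpha_Q$ be the supremum of $\alpha$ on $3Q\times[r_Q/2,r_Q]$. We call $\alpha$ a \emph{Carleson function} if $\sum_{Q\subset R}\alpha_Q^2|Q|\le C|R|$ for all dyadic $R$.

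\begin{definition}\label{d:law}
A random field $A$ on $\R^d_+$ is \emph{DKP in law} if $A(X)=\cA(P(X),X)$. Here $\cA(m,\cdot)$ is a jointly measurable family of random coefficient fields, indexed by the points $m$ of a metric space, and:
\begin{enumerate}
\item[(a)] the law of the family $\cA$ is invariant under horizontal translations;
\item[(b)] its restrictions to $\{t\in I\}$ and $\{t\in J\}$ are independent if $\dist(\log I,\log J)\ge1$;
\item[(c)] $\|\cA(m,X)-\cA(m',X)\|_{L^q(\Pp)}\le C_q\dist(m,m')$ for all $q<\infty$;
\item[(d)] $P$ is deterministic and locally Lipschitz, and $t|\nabla P|$ is a Carleson function, where $|\nabla P|$ is the local Lipschitz constant.
\end{enumerate}
\end{definition}

\begin{theorem}\label{t:ann}
If $A$ is DKP in law, then its expected elliptic measure is $A_\infty$. More precisely, for each $\gamma>0$ there is $c>0$, depending only on $\gamma,d,\lambda$ and the constants in Definition~\ref{d:law}, such that $\E\,\omega^{X_\Delta}(E)\ge c$ whenever $E\subset\Delta$ and $|E|\ge\gamma|\Delta|$.
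\end{theorem}

\begin{remark}
We add some comments on the scope of these results.
\begin{itemize}
\item For constant $\e$, \eqref{e:crit} is the DKP threshold. In general, the oscillation $\eta$ is replaced by the central limit scaling $\eta\e^{d/2}$.
\item In the half-space with $D=t$ and constant $\eta,\e$, the law of $A$ is invariant under dilations. By Theorem~\ref{t:dich} and the locality property (F3) below, $\omega$ is singular however small $\e$ is. Hence no solution is comparable to $t$ near a boundary point. For these media, the obstruction noted in \cite{DGQM} cannot be removed.
\item For $\cA(m,X)=m$, Theorem~\ref{t:ann} is the Kenig-Pipher theorem for symmetric matrices. Our proof does not use that theorem.
\item Our media are random, so the periodic result of \cite{DGQM} is not a special case of Theorem~\ref{t:main}. The positivity of $\ba'$ serves only for the second bound in \eqref{e:mom} and its consequences.
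\end{itemize}
\end{remark}

Several ideas are borrowed. Differentiating elliptic measure along a segment of operators goes back to Dahlberg \cite{Da}, and Lemma~\ref{l:sens} is close to the comparison theorems of Ancona \cite{An}. The reduction to a bounded square function follows \cite{FKP}. Combining sensitivity estimates with a functional inequality is the method of Naddaf and Spencer and of Gloria and Otto \cite{GO}. The fractional moment is bounded by a change of measure, as in \cite{DGLT}. The blow-up argument follows \cite{HMMTZ}. The model for the dichotomy is Kakutani's theorem on product measures \cite{Ka}.

\section{Sensitivity of elliptic measure}\label{s:sens}

In this section $\Omega$ is either a domain as in Theorem~\ref{t:dich} or the half-space. We dilate $\Omega$ and choose the pole $X_0$ so that $\delta(X_0)$ is a large constant. In the half-space, $X_0$ lies above the origin. Let $G$ be the Green function with pole $X_0$. We use the following standard facts \cite{CFMS,LS,AHMT,KM}. They hold for $\Delta=\Delta(x,r)$ with $r\lesssim1$. The constants, including $C_0$ and $\beta\in(0,1)$, depend only on $\Omega$ and $\lambda$.

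\begin{enumerate}
\item[(F1)] $\omega(2\Delta)\approx\omega(\Delta)\approx r^{d-2}G(X_\Delta)$, and $\omega^{X_\Delta}(E)\approx\omega(E)/\omega(\Delta)$ for $E\subset\Delta$.
\item[(F2)] Solutions with Lipschitz data are $\beta$-H\"older up to the boundary, with scale-invariant bounds. If $u,v$ are positive solutions in $\Omega\cap B(x,C_0r)$ that vanish on $\Delta(x,C_0r)$, then for $Y,Y'\in\Omega\cap B(x,r)$,
\[
u(Y)\lesssim\Big(\frac{\delta(Y)}r\Big)^\beta u(X_\Delta),\qquad \Big|\log\frac{u(Y)v(Y')}{v(Y)u(Y')}\Big|\lesssim\Big(\frac{|Y-Y'|}r\Big)^\beta .
\]
\item[(F3)] If $A=A'$ in $B(x,C_0r)$, then $\omega(E)/\omega(\Delta)\approx\omega'(E)/\omega'(\Delta)$ for $E\subset\Delta$.
\end{enumerate}

By (F3), replacing $A$ by $\Id$ on $\{\delta\ge1\}$ changes $\omega$ by a bounded factor on bounded sets. We make this replacement for all fields in Sections~\ref{s:sens}--\ref{s:ann}.

Cover $\{\delta<1\}$ by Whitney cubes $W$, of dyadic side $r_W\approx\delta|_W$ and diameter at most $\frac1{100}\dist(W,\po)$. Let $\Delta_W$ be a surface ball of radius $r_W$ centered at a point nearest to $W$. Let $p>2$ be Meyers' exponent, define $q$ by $\frac1p+\frac1q=\frac12$, and set $[B]_W=(\fint_W|B|^q)^{1/q}$.

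A ball $\Delta(x,r)$ is \emph{admissible} if $r\lesssim1$ and $|x-X_0|\lesssim1$. For such $x$ and $L\ge1$, we have $\omega(\Delta(x,L))\approx1$. A \emph{bump} on an admissible ball is a $C/r$-Lipschitz function $\varphi$ with $c\mathbf 1_{\Delta(x,cr)}\le\varphi\le\mathbf 1_{\Delta(x,r)}$. The \emph{influence} of $W$ on $\Delta(x,r)$ is
\[
\pi_W:=\Big(\frac{r_W}{L_W}\Big)^\beta\frac{\omega(\Delta_W)}{\omega(\Delta(x,L_W))},\qquad L_W:=r+\dist(x,W).
\]
The balls $\Delta_W$ with $r_W=t$ and $L_W\approx L$ have bounded overlap and lie in $\Delta(x,CL)$. By doubling, and summing over dyadic values of $L_W$,
\begin{equation}\label{e:layer}
\sum_{r_W=t,\ L_W\ge L}\pi_W\lesssim\Big(\frac t{\max(t,r,L)}\Big)^\beta .
\end{equation}

\begin{lemma}\label{l:sens}
Let $\varphi$ be a bump on $\Delta(x,r)$, and let $u(X)=\omega^X(\varphi)$. Then
\begin{equation}\label{e:grad}
\Big(\fint_{2W}|\nabla G|^p\Big)^{\frac1p}\lesssim\frac{\omega(\Delta_W)}{r_W^{d-1}},\qquad
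\Big(\fint_{2W}|\nabla u|^p\Big)^{\frac1p}\lesssim\frac1{r_W}\Big(\frac{r_W}{L_W}\Big)^\beta\frac{\omega(\varphi)}{\omega(\Delta(x,L_W))}.
\end{equation}
For two fields $A_0,A_1$ and $A_\theta=(1-\theta)A_0+\theta A_1$,
\begin{align}
|\omega_0(\varphi)-\omega_1(\varphi)|&\lesssim\sum_W[A_0-A_1]_W\Big(\frac{r_W}{L_W}\Big)^\beta\frac{\omega_0(\Delta_W)\,\omega_1(\varphi)}{\omega_1(\Delta(x,L_W))},\label{e:mixed}\\
|\partial_\theta\log\omega_\theta(\varphi)|&\lesssim\sum_W[A_0-A_1]_W\,\pi_W^\theta .\label{e:der}
\end{align}
If $A_0=A_1$ outside $\{t\le\delta\le Ct\}$, then $\omega_0(\Delta)\approx\omega_1(\Delta)$ for all admissible $\Delta$. If $A_0=A_1$ outside $\{\delta\le Ct\}$, the same holds for all admissible $\Delta$ of radius at least $t$.
\end{lemma}

\begin{proof}
By the inequalities of Meyers and Caccioppoli, \eqref{e:grad} reduces to bounding oscillations on $4W$. For $G$ we use (F1). If $L_W\lesssim r$, the bound for $u$ is its H\"older continuity. If $L_W\gg r$, then $u\lesssim\omega(\varphi)/\omega(\Delta(x,L_W))$ at distance $\approx L_W$ from $x$. This follows from (F1) and (F2), and from the maximum principle when $L_W\ge1$. As $u$ vanishes on the boundary there, (F2) gives the extra factor $(r_W/L_W)^\beta$.

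The function $u_1-u_0$ has zero trace, and $-\nabla\cdot A_0\nabla(u_1-u_0)=\nabla\cdot(A_1-A_0)\nabla u_1$. Thus
\begin{equation}\label{e:res}
\omega_1(\varphi)-\omega_0(\varphi)=-\int(A_1-A_0)\nabla u_1\cdot\nabla G_0 .
\end{equation}
H\"older's inequality and \eqref{e:grad} give \eqref{e:mixed}. Applying \eqref{e:res} to $A_\theta,A_{\theta'}$ and letting $\theta'\to\theta$ gives \eqref{e:der}. The last two claims follow from \eqref{e:der} and \eqref{e:layer}.
\end{proof}

So a whole layer of coefficients changes $\omega$ only by a bounded factor. This has a useful probabilistic consequence. For $I\subset(0,\infty)$, let $\cF(I)$ be the $\sigma$-field generated by the restriction to $\{\delta\in I\}$ of $g$ in \eqref{e:model}, or of $\cA$ in Definition~\ref{d:law}. In both cases $\cF(I)$ and $\cF(J)$ are independent if $\dist(\log I,\log J)\ge1$. A random field is \emph{adapted} if its restriction to $\{\delta\in I\}$ is $\cF(I)$-measurable for all $I$. A \emph{monomial} is a random variable comparable to a product of boundedly many factors $\omega_i(\Delta_i)^{\gamma_i}$. Here the $\omega_i$ belong to adapted fields, the $\Delta_i$ are admissible, and $|\gamma_i|\le2$.

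\begin{lemma}\label{l:dec}
If $\Theta$ is a monomial and $V\ge0$ is $\cF([t,Ct])$-measurable, then $\E[\Theta V]\approx\E\Theta\;\E V$. Moreover, for an adapted field, $\mu=\E\omega$ satisfies
\begin{equation}\label{e:pole}
\mu(E)\approx\mu(\Delta)\;\E\,\omega^{X_\Delta}(E)\qquad\text{for $\Delta$ admissible and }E\subset\Delta .
\end{equation}
\end{lemma}

\begin{proof}
Replace all fields by $\Id$ on $\{t/e\le\delta\le eCt\}$. By Lemma~\ref{l:sens}, this changes the product by a bounded factor, and the new product is independent of $V$.

For \eqref{e:pole}, write $\omega(E)\approx\omega(\Delta)\omega^{X_\Delta}(E)$. By (F3), the second factor is comparable to an $\cF((0,C_0r])$-measurable variable. By Lemma~\ref{l:sens}, the first is comparable to an $\cF([eC_0r,\infty))$-measurable one.
\end{proof}

\section{Proof of Theorem~\ref{t:dich}}

Fix a bump $\varphi$ on $\Delta=\Delta(x,r)$, and set $u(X)=\omega^X(\varphi)$ and $Z=\omega(\varphi)$. By doubling, $M(\Delta)\approx Z/\E Z$. Steps 1--3 prove \eqref{e:mom}, and Steps 4 and 5 deduce the dichotomy.

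\step1 A Lipschitz estimate for $A$.\\
For $Y\in W$ with $\delta(Y)\le\frac12$, let $\cX(Y)$ be the best constant such that
\[
\fint_{B(Y,2\ell(Y))}|\nabla v|^2\le\cX(Y)\fint_{B(Y,r_W/2)}|\nabla v|^2
\]
for all $A$-solutions $v$ in $B(Y,r_W/2)$. We claim that
\begin{equation}\label{e:X}
\E\,\cX(Y)^2\lesssim1 .
\end{equation}

Let $A^Y=\ba(g^Y)$ be the field \eqref{e:stat} with $\eta$ and $\ell$ frozen at $Y$. By \eqref{e:mono}, the Gaussian variable $g(X)-g^Y(X)$ has standard deviation $\lesssim|X-Y|/r_W$. Set $B_j=B(Y,2^{-j-1}r_W)$ and $\zeta_j=(\fint_{B_j}|A-A^Y|^q)^{1/q}$. Then $\|\zeta_j\|_{L^n(\Pp)}\lesssim2^{-j}\sqrt n$ for $n\ge q$. Hence $\sum_j\zeta_j$ has bounded exponential moments of every order.

Let $E_j=(\fint_{B_j}|\nabla v|^2)^{1/2}$. For $j\ge1$, let $v_j$ be the $A^Y$-solution in $B_j$ equal to $v$ on $\partial B_j$. The energy estimate and Meyers' inequality give $(\fint_{B_j}|\nabla(v-v_j)|^2)^{1/2}\lesssim\zeta_jE_{j-1}$. If $B_n$ has radius at least $r_*$, write
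\[
v=v_1+\sum_{j=2}^n(v_j-v_{j-1})+(v-v_n)\qquad\text{in }B_n,
\]
and apply Proposition~\ref{p:lip} to all terms but the last. This gives $E_n\le CE_0+C\sum_{j\le n}\zeta_jE_{j-1}$, so $E_n\lesssim E_0\exp(C\sum\zeta_j)$. Below the radius $r_*$ we lose only the ratio of volumes. Thus $\cX(Y)\lesssim(r_*/\ell(Y))^d\exp(C\sum\zeta_j)$, and \eqref{e:X} follows.

\step2 Proof of the first bound in \eqref{e:mom}.\\
Shifting $\xi$ by $h\in L^2(\R^d)$ adds $Kh$ to $g$, and $|Kh|\le\|h\|_{L^2}$. By Lemma~\ref{l:sens}, the bounded variable $\log Z$ is Lipschitz along such shifts. By \eqref{e:res}, its Malliavin derivative is
\[
\mathrm D_Y\log Z=-\frac1Z\int_{\{\delta<1\}}K(X,Y)\,\ba'(g)\nabla u\cdot\nabla G\,dX .
\]
The part $\{\delta\ge\frac14\}$ of this integral has norm $\lesssim1$ in $L^2(dY)$, by Minkowski's inequality, \eqref{e:grad} and \eqref{e:layer}. For $Y\in W$, the remaining part is at most
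\[
\frac CZ\,\eta\ell^{d/2}\,\cX(Y)\Big(\fint_{2W}|\nabla u|^2\fint_{2W}|\nabla G|^2\Big)^{\frac12}\lesssim s(r_W)^{\frac12}\,r_W^{-d/2}\,\pi_W\,\cX(Y),
\]
where we set $\cX(Y)=0$ for $\delta(Y)>\frac12$. Since $\pi_W\lesssim1$,
\[
\|\mathrm D\log Z\|_{L^2}^2\lesssim1+\sum_Ws(r_W)\,\pi_W\fint_W\cX^2 .
\]
By \eqref{e:layer} and \eqref{e:mono}, $\sum_Ws(r_W)\pi_W\lesssim1+\Sigma(r)$. For $|\gamma|\le2$, the variable $Z^\gamma\pi_W$ is a monomial. The Gaussian logarithmic Sobolev inequality \cite{Bo}, Lemma~\ref{l:dec} and \eqref{e:X} now give
\[
\operatorname{Ent}(Z^\gamma)\le\frac{\gamma^2}2\,\E\big[Z^\gamma\|\mathrm D\log Z\|_{L^2}^2\big]\lesssim\gamma^2(1+\Sigma(r))\,\E Z^\gamma .
\]
We conclude by Herbst's argument. The function $\gamma^{-1}\log\E Z^\gamma$ is smooth through $\gamma=0$, and its derivative is $\operatorname{Ent}(Z^\gamma)/(\gamma^2\E Z^\gamma)$. Integrating from $1$ to $\pm2$ gives the bound.

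\step3 Proof of the second bound in \eqref{e:mom}.\\
We show that raising the conductivity near other boundary points lowers $\E Z$ by a definite factor at each scale.

The capacity density condition implies that $\po$ is uniformly perfect. So there are $y_k\in\po$ such that $L_k=|y_k-x|$ satisfies $L_1\approx1$ and $4\le L_k/L_{k+1}\le C$. We keep the indices with $L_k\ge4r$. Let $\kappa>0$ be small, and set $\rho_k=\kappa L_k$, $s_k=s(\rho_k)$ and $X_k=X_{\Delta(y_k,\rho_k)}$. Constants do not depend on $\kappa$ until we fix it. For $j=1,2,3$, put
\[
U_k^j=\{X\in\Omega\cap B(y_k,jC_1\rho_k):\ \delta(X)>\rho_k/(jC_1)\}.
\]
By (F2), if $C_1$ is large, $U_k^1$ contains the doubles of the balls of a Harnack chain from $X_k$ to a point where $G\le\frac12G(X_k)$. On each ball, the oscillation of $G$ is controlled by the energy on its double. Therefore
\begin{equation}\label{e:low}
\int_{U_k^1}|\nabla G|^2\gtrsim G(X_k)^2\rho_k^{d-2}.
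\end{equation}

For small $\gamma>0$, let $h=\sum_kh_k$ with $h_k=\gamma s_k^{1/2}\rho_k^{-d/2}\mathbf 1_{U_k^2}$. Then
\[
\|h\|_{L^2}^2\lesssim\gamma^2\sum_ks_k,\qquad c\gamma s_k\mathbf 1_{U_k^1}\le Kh_k\le C\gamma s_k\mathbf 1_{U_k^3}.
\]
The sets $U_k^3$ are disjoint, so $0\le Kh\le1$. Evaluate $Z,u,G,\omega$ at the noise $\xi+\theta h$, for $0\le\theta\le1$. By \eqref{e:res},
\[
\partial_\theta Z=-\sum_kJ_k,\qquad J_k=\int Kh_k\;\ba'(g+\theta Kh)\nabla u\cdot\nabla G .
\]
Let $\tau_k=u(X_k)/G(X_k)$ and $\Theta_k=\tau_kG(X_k)^2\rho_k^{d-2}$. Both $u$ and $G$ vanish on $\Delta(y_k,L_k/2)$. By (F2), $|u-\tau_kG|\lesssim\kappa^\beta\tau_kG(X_k)$ on $\Omega\cap B(y_k,6C_1\rho_k)$. By Caccioppoli's inequality, replacing $u$ by $\tau_kG$ in $J_k$ costs at most $C\kappa^\beta\gamma s_k\Theta_k$. After this replacement the integrand is nonnegative.

The event $H_k=\{\fint_{U_k^1}g^2\le2\}$ has probability at least $\frac12$. On $H_k$, the set $\{|g|>T\}$ fills a fraction at most $2/T^2$ of $U_k^1$. By Meyers' inequality, for a large constant $T$, this set carries at most half of the energy \eqref{e:low}. Off this set, $\ba'(g+\theta Kh)\ge c\Id$. We obtain
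\[
J_k\ge\gamma s_k\Theta_k\,(c\mathbf 1_{H_k}-C\kappa^\beta).
\]
By (F1) and (F2), $\tau_k\approx ZL_k^{d-2}\omega(\Delta(x,L_k))^{-2}$, and so
\[
\Theta_k\approx\kappa^{2-d}\,Z\;\frac{\omega(\Delta(y_k,\rho_k))^2}{\omega(\Delta(x,L_k))^2}.
\]
Lemma~\ref{l:dec} gives $\E[\Theta_k\mathbf 1_{H_k}]\gtrsim\E\Theta_k$, uniformly in $\kappa$. We now fix $\kappa$ so small that $\E J_k\gtrsim\gamma s_k\E\Theta_k$. By doubling, $\Theta_k\gtrsim Z$. Integrating in $\theta$,
\[
\E Z(\xi+h)\le\exp\Big(-c\gamma\sum_ks_k\Big)\,\E Z(\xi).
\]
Let $\mathcal R=\exp(\xi(h)-\frac12\|h\|_{L^2}^2)$. The Cameron-Martin formula gives $\E Z(\xi+h)=\E[Z\mathcal R]$, and $\E\mathcal R^{-1}=\exp\|h\|_{L^2}^2$. By Cauchy-Schwarz,
\[
(\E Z^{1/2})^2\le\E[Z\mathcal R]\;\E\mathcal R^{-1}\le\exp\Big((C\gamma^2-c\gamma)\sum_ks_k\Big)\,\E Z .
\]
We fix $\gamma$ small, and note that $\sum_ks_k\ge c\Sigma(r)-C$ by \eqref{e:mono}.

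\step4 Singularity when $\Sigma(0)=\infty$.\\
Let $k(y)=\limsup_jM(\Delta(y,2^{-j}))$. At $\mu$-almost every point this is a limit, and it equals the density of the part of $\omega$ that is absolutely continuous with respect to $\mu$. By Fatou's lemma and \eqref{e:mom}, $\E\int k^{1/2}d\mu=0$. So $\omega\perp\mu$ almost surely. Every fixed $\mu$-null set is almost surely $\omega$-null. The Lebesgue decomposition of $\nu$ with respect to $\mu$ then gives $\omega\perp\nu$.

\step5 The $A_\infty$ property when $\Sigma(0)<\infty$.\\
By Fatou's lemma, Cauchy-Schwarz and \eqref{e:mom}, $\E[M(\Delta)/k(y)]\le C$ for all $\Delta$ and $y$. Hence, for a small $c_0$, the event
\[
\mathcal G_\Delta=\big\{\mu(\{y\in\Delta:k(y)<c_0M(\Delta)\})\le\tfrac18\mu(\Delta)\big\}
\]
has probability at least $\frac34$. We must pass from one ball to all balls at once.

By the Gaussian isoperimetric inequality \cite{Bo}, outside an event of probability $e^{-R^2/2}$ we can write $\xi=\xi'+h$ with $\xi'\in\mathcal G_\Delta$ and $\|h\|_{L^2}\le R$. For each dyadic $r$, apply this with $R^2=2(d+1)\log(1/r)$ to the $O(r^{-d})$ balls of radius $r$ centered on an $r$-net of $\po$. By Borel-Cantelli, almost surely the decomposition exists for all small net balls.

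Fix such a ball $\Delta$, and let $A'$ be the field given by $\xi'$. Let $A''=A'$ on $\{\delta<2C_0r\}$ and $A''=A$ elsewhere. We have $|Kh(X)|^2\le\eta^2\int_{B(X,\ell(X))}h^2$, and so $\fint_W|A-A'|^2\lesssim s(r_W)\int_{2W}h^2$. Since $s$ is nondecreasing, $s(r)\log(1/r)\le2\int_r^{\sqrt r}s\frac{dt}t\to0$. For small $r$ it follows that
\begin{equation}\label{e:WP}
\sum_W\fint_W|A-A''|^2\le Cs(r)R^2\le1 .
\end{equation}

Call $W$ \emph{bad} if $r_W=2^{-j}r$ with $j\ge j_0$ and $\fint_W|A-A''|^2>j^{-2q}$. By \eqref{e:WP}, there are at most $j^{2q}$ bad cubes in generation $j$. The other cubes of this generation satisfy $[A-A'']_W\lesssim j^{-2}$. Let $F$ be the set of $y\in\Delta$ that lie within $2^{-j/2}r$ of a bad cube of generation $j$, for some $j\ge j_0$. By (F1) and (F2), $\mu(\Delta(y,\rho))\lesssim(\rho/r)^\beta\mu(\Delta)$ for $y\in\Delta$ and $\rho\le r$. Hence, for a large constant $j_0$,
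\[
\mu(F)\le C\sum_{j\ge j_0}j^{2q}2^{-\beta j/2}\mu(\Delta)\le\tfrac18\mu(\Delta).
\]
Let $y\in\Delta\setminus F$ and $\rho\le r$. Apply \eqref{e:der} to $A$, $A''$ and a bump on $\Delta(y,\rho)$. By \eqref{e:layer}, the sum there is at most
\[
Cj_0+C\sum_{j\ge j_0}\big(j^{-2}+2^{-\beta j/2}\big)\le C .
\]
Thus $\omega(\Delta(y,\rho))\approx\omega''(\Delta(y,\rho))$. Also $\omega(\Delta)\approx\omega''(\Delta)$ by Lemma~\ref{l:sens}. Applying (F3) to $A''$ and $A'$ on $2\Delta$, we find $k(y)/M(\Delta)\approx k'(y)/M'(\Delta)$ on $\Delta\setminus F$.

Since $\xi'\in\mathcal G_\Delta$, we have $k\gtrsim M(\Delta)$ on a subset of $\Delta$ of measure at least $\frac34\mu(\Delta)$. If $E\subset\Delta$ and $\mu(E)\ge\frac12\mu(\Delta)$, then $\omega(E)\ge\int_Ek\,d\mu\gtrsim\omega(\Delta)$. Every surface ball contains one of our small net balls, with a ratio of radii bounded by a random constant. Both measures are doubling, so $\omega\in A_\infty(\mu)$.\qed

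\section{Proof of Theorem~\ref{t:ann}}\label{s:ann}

We use the boxes $W_Q=Q\times[r_Q/2,r_Q]$ with $r_Q\le1$ in place of Whitney cubes, and index by $Q$. Each box is covered by boundedly many Whitney cubes, so Section~\ref{s:sens} applies. Let
\[
\alpha=t|\nabla P|,\qquad S(y)=\sum_{Q\ni y,\ r_Q\le1}\alpha_Q^2,\qquad\mu=\E\omega .
\]
Note that $\alpha\lesssim1$. For dyadic $h\le1$, set
\[
\varphi_x(y)=\prod_{i=1}^N\Big(1-\frac{|y_i-x_i|}h\Big)_+,\qquad f_h(x)=h^{-N}\mu(\varphi_x).
\]
Let $\tilde f_h$ be the same function for the parameter field $P_h(y,t)=P(y,\max(t,h))$. Let $I=[-10,10]^N$, and let $v$ range over $\{-h,0,h\}^N$.

\step1 Almost invariance under translations.\\
We prove that
\begin{equation}\label{e:trans}
\sum_{h}\sum_v\int_I\frac{|f_h(x)-\tilde f_h(x+v)|^2}{f_h(x)}\,dx\lesssim1+\int S\,d\mu .
\end{equation}
Fix $h$ and $v$. Let $A_0=A$ and $A_1(y,t)=\cA(P_h(y+v,t),(y,t))$. By (a), $A_1$ has the law of a translate of the field with parameter $P_h$. Moving the pole by $v$ costs a factor $1+O(h)$. Hence
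\begin{equation}\label{e:shift}
h^{-N}\E\omega_1(\varphi_x)=(1+O(h))\tilde f_h(x+v).
\end{equation}
Join $(y,t)$ to $(y+v,\max(t,h))$ by a vertical and a horizontal segment. By (c), $\E[A_0-A_1]_Q\lesssim e_Q$, where
\[
e_Q=\frac h{r_Q}\,\alpha_Q\quad\text{if }r_Q>h,\qquad e_Q=\sum_{Q'\supset Q,\ r_{Q'}\le h}\alpha_{Q'}\quad\text{if }r_Q\le h .
\]
Call $Q$ \emph{near} if $Q\subset2I$, and \emph{far} otherwise.

We first claim that for $x\in I$ and $L\ge h$,
\begin{equation}\label{e:gron}
\E\Big[\frac{\omega_0(\Delta(x,L))}{\omega_1(\Delta(x,L))}\,\omega_1(\varphi_x)\Big]\lesssim\mu(\varphi_x).
\end{equation}
We may assume $L\le1$. Let $\varphi'$ be a bump on $\Delta(x,L)$, and let $\Theta_\theta=\omega_0(\varphi')\omega_\theta(\varphi_x)/\omega_\theta(\varphi')$. By \eqref{e:der}, $|\partial_\theta\Theta_\theta|\lesssim\Theta_\theta\sum_Q[A_0-A_1]_Q\,\hat\pi_Q$, where $\hat\pi_Q$ is the sum of the influences on the two balls. By \eqref{e:layer}, the far cubes and those with $r_Q\le h$ contribute $O(\Theta_\theta)$. For the other cubes, Lemma~\ref{l:dec} lets us replace $[A_0-A_1]_Q$ by $Ch/r_Q$ in the expectation, and $\sum_{r_Q>h}(h/r_Q)\hat\pi_Q\lesssim1$. Thus $|\partial_\theta\E\Theta_\theta|\lesssim\E\Theta_\theta$. Since $\Theta_0=\omega_0(\varphi_x)$, this proves \eqref{e:gron}. Taking $L=1$ gives $\E\omega_1(\varphi_x)\lesssim\mu(\varphi_x)$.

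Next we take expectations in \eqref{e:mixed}, starting with the far cubes. For them, $\omega_1(\Delta(x,L_Q))\approx1$. Let $\tau=1/(4N)$. The far cubes with $r_Q/L_Q\le h^\tau$ contribute at most $Ch^{\tau\beta/2}\E\omega_1(\varphi_x)$, because $\omega_0$ has mass one. The other far cubes have $r_Q\ge h^\tau$ and $L_Q\le h^{-\tau}$. There are $O(h^{-1/2})$ of them, and by Lemma~\ref{l:dec} each contributes at most $Ch^{1-\tau}\E\omega_1(\varphi_x)$. For the near cubes we use Lemma~\ref{l:dec} directly. With \eqref{e:shift}, we get
\begin{equation}\label{e:diff}
|f_h(x)-\tilde f_h(x+v)|\lesssim h^cf_h(x)+\sum_{Q\text{ near}}e_Q\Pi_Q(x),
\end{equation}
where
\[
\Pi_Q(x)=h^{-N}\Big(\frac{r_Q}{L_Q}\Big)^\beta\,\E\Big[\frac{\omega_0(Q)\,\omega_1(\varphi_x)}{\omega_1(\Delta(x,L_Q))}\Big],\qquad L_Q\approx h+\dist(x,W_Q).
\]

We apply Schur's test with the weights $w_Q=\min(1,h/r_Q)$. The two bounds needed are
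\begin{equation}\label{e:schur}
\sum_Qw_Q\Pi_Q(x)\lesssim f_h(x),\qquad\int_I\Pi_Q(x)\,dx\lesssim\min(1,r_Q/h)^\beta\mu(Q).
\end{equation}
For the first, the cubes with $r_Q=t$ and $L_Q\approx L$ satisfy $\sum\omega_0(Q)\lesssim\omega_0(\Delta(x,L))$. By \eqref{e:gron}, their $\Pi_Q(x)$ add up to at most $C(t/L)^\beta f_h(x)$. We then sum over dyadic $L\gtrsim\max(t,h)$, and over $t$. For the second, doubling shows that the integral of $h^{-N}\omega_1(\varphi_x)/\omega_1(\Delta(x,L))$ over $\{x\in I:L_Q\approx L\}$ is bounded. We again sum over $L$.

By \eqref{e:diff}, \eqref{e:schur} and Cauchy-Schwarz, the integral in \eqref{e:trans} is at most a constant times
\[
h^{2c}+\sum_{r_Q>h}\frac h{r_Q}\,\alpha_Q^2\,\mu(Q)+\sum_{j\ge0}2^{-\beta j}(j+1)\sum_{i=0}^j\ \sum_{r_Q=2^{-i}h}\alpha_Q^2\,\mu(Q).
\]
Summing over $h$ gives \eqref{e:trans}, since $\sum_Q\alpha_Q^2\mu(Q)=\int S\,d\mu$.

\step2 The case of bounded $S$.\\
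The refinement identity for tent functions reads $f_{2h}=\sum_vc_vf_h(\cdot+v)$, where the weights $c_v$ are the tensor products of $(\frac14,\frac12,\frac14)$. Let $\Psi(z)=(1+z)\log(1+z)$, so that $\Psi\ge0$ and $\Psi''(z)\le1/z$. By doubling, $f_h(x+v)\approx f_h(x)$. Taylor's formula at $f_{2h}(x)$ gives
\[
\sum_vc_v\Psi(f_h(x+v))\le\Psi(f_{2h}(x))+C\sum_v\frac{|f_h(x+v)-f_h(x)|^2}{f_h(x)} .
\]
Let $I_h=[-3-h,3+h]^N$, and integrate over $I_{2h}$. The left side becomes at least $\int_{I_h}\Psi(f_h)$. In the last term we insert $\tilde f_h(x+v)$, and use the terms $v$ and $0$ of \eqref{e:trans}. Summing over $h$,
\[
\sup_h\int_{[-3,3]^N}\Psi(f_h)\lesssim1+\int S\,d\mu\le1+\sup S .
\]
Since $f_h\rightharpoonup\mu$, the measure $\mu$ has a density on $[-2,2]^N$ with bounded $L\log L$ norm.

The hypotheses, including the bound on $S$, are preserved when a dyadic cube of side at most $1$ is rescaled to the unit cube. Therefore $\E\omega^{X_\Delta}(E)\to0$ as $|E|/|\Delta|\to0$, uniformly over balls $\Delta$ of radius at most $1$ and $E\subset\Delta$. By \eqref{e:pole}, $\mu$ is an $A_\infty$ weight on $[-2,2]^N$. In particular, $\mu(F)\ge c(\gamma,\sup S)>0$ for $F\subset[-2,2]^N$ with $|F|\ge\gamma$.

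\step3 The general case.\\
We use the following consequence of the main lemma of Dahlberg, Jerison and Kenig \cite{DJK}, valid for every coefficient field. Let $F\subset\Delta(x_0,r)$ be compact, $d_F=\dist(\cdot,F)$, and $X=(x_0,5r)$. The elliptic measure of the sawtooth domain $U_F=\{d_F(x)<t<10r\}$ satisfies
\begin{equation}\label{e:DJK}
\omega^X(F)^{C}\lesssim\omega^X_{U_F}(F)\le\omega^X(F),\qquad C=C(d,\lambda)\ge1 .
\end{equation}

After a dyadic rescaling, the ball $\Delta$ of the theorem has radius in $(\frac12,1]$ and center in $[0,1]^N$. By (d) and Chebyshev's inequality, there is a compact $F\subset E$ with $|F|\ge\frac12|E|$ and
\[
\sum_{Q:\ z\in C_2Q,\ r_Q\le C_2}\alpha_Q^2\le C/\gamma\qquad\text{for all }z\in F,
\]
where $C_2$ is a large dimensional constant. Let $P^*(x,t)=P(x,\max(t,d_F(x)))$, and mark the corresponding objects with a star.

We check that $S^*$ is bounded. Let $y\in Q$, and let $z\in F$ be nearest to $y$. If $r_Q\le d_F(y)/(10d)$, then $d_F\approx d_F(y)$ on $3Q$, and $\alpha_Q^*\lesssim r_Q/d_F(y)$. Otherwise, $\alpha_Q^*$ is controlled by boundedly many $\alpha_{Q'}$ with $r_{Q'}\approx r_Q$ and $z\in C_2Q'$. Hence $S^*\lesssim1/\gamma$.

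Steps 1 and 2 used (d) only through the bound $\alpha\lesssim1$, so $\E\omega^*(F)\ge c(\gamma)$. Since $A^*=A$ on $U_F$, two applications of \eqref{e:DJK} give $\omega(F)\gtrsim\omega^*(F)^C$. Jensen's inequality concludes the proof.\qed

\section{Proof of Theorem~\ref{t:main}}

Ahlfors regularity implies the capacity density condition, so (ii) follows from Theorem~\ref{t:dich}. In Steps 1--3 we assume that $\po$ is uniformly rectifiable. We first show that, for all $\eta$ and $\e$ as in \eqref{e:mono},
\begin{equation}\label{e:mean}
\mu=\E\omega\in A_\infty(\sigma).
\end{equation}

We need two geometric facts. First, $\Omega$ is chord-arc \cite{AHMNT}. By \cite{DJ}, each $\Delta(x,r)$ then contains a set $F_0$ with $\sigma(F_0)\ge cr^N$, such that $y+(\Gamma\cap B(0,cr))\subset\Omega$ for all $y\in F_0$ and one open circular cone $\Gamma$ of aperture $c$. Second,
\begin{equation}\label{e:hess}
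\sum_{W\subset B(x,r)}\big(r_W\sup_W|\nabla^2D|\big)^2r_W^N\lesssim r^N .
\end{equation}
This is the comparison with flat measures of \cite{DFM,DEM}. On $W$, the function $D$ and its first two derivatives agree with those of a flat measure up to a scale-invariant error $C\sum_j2^{-j}\alpha_\sigma(2^jC\Delta_W)$. Tolsa's numbers $\alpha_\sigma$ satisfy a square Carleson condition \cite{To}. For a flat measure of codimension one, the function \eqref{e:D} is affine on each side of the hyperplane.

\step1 Flattening the distance.\\
Let $\Delta$ have radius $r\le1$, and let $E\subset\Delta$ with $\sigma(\Delta\setminus E)\le\frac12\sigma(F_0)$. Choose a compact $F_1\subset E\cap F_0$ with $\sigma(F_1)\gtrsim r^N$ and diameter less than $r_1=c_1r$, where $c_1$ is small. In coordinates whose vertical axis is that of $\Gamma$, the set $F_1+\Gamma$ is the domain above a Lipschitz graph $\phi$, and $F_1$ lies on the graph. Let $F\subset\R^N$ be the projection of $F_1$.

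Let $\rho(x,t)=(x,Ct+\vartheta_t*\phi(x))$, with $\vartheta$ a standard mollifier, be the Dahlberg-Kenig-Stein map; see \cite{KP}. It is bi-Lipschitz from $\R^d_+$ onto $F_1+\Gamma$, and $t|\nabla^2\rho|$ is a Carleson function. If $c_1$ is small, $\rho$ maps $\{d_F<8t,\ t<40r_1\}$ into $\Omega$, and $\delta\circ\rho\approx t$ on that set.

Let $U_F=\{d_F<t<10r_1\}$. Take a smooth $0\le\chi\le1$, equal to $1$ on $U_F$, supported in $\{d_F<4t,\ t<20r_1\}$, and with $t|\nabla\chi|+t^2|\nabla^2\chi|\lesssim1$. Define
\[
\tilde D=\chi\,D\circ\rho+(1-\chi)t,\qquad b=\tilde D/t\approx1 .
\]
The indicator of the support of $\nabla\chi$ is a Carleson function. Indeed, each box that meets this support has $r_Q\approx r_1$, or $CQ$ contains a ball of radius $\approx r_Q$ on which $d_F\approx r_Q$, and these balls have bounded overlap. With \eqref{e:hess}, it follows that $\alpha=t|\nabla^2\tilde D|$ is a Carleson function.

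We claim that $t|\nabla b|$ is one too. Fix $Q$, and set $a_Q=\sum_{Q'\subset Q}\alpha_{Q'}(r_{Q'}/r_Q)^d$. Let $T$ be the affine Taylor polynomial of $\tilde D$ at the center of $W_Q$. On $W_{Q''}$ with $Q''\subset Q$, we have $|\nabla(\tilde D-T)|\lesssim\sum_{Q''\subset Q'\subset Q}\alpha_{Q'}$. So the average of $|\nabla(\tilde D-T)|$ on $Q\times(0,r_Q)$ is $\lesssim a_Q$. Integrating vertically and using $\tilde D(x,0)=0$, we find $\fint_Q|T(x,0)|\,dx\lesssim r_Qa_Q$. As $T$ is affine, this gives, with $\tau=\partial_tT$,
\[
|\tilde D-\tau t|+r_Q|\nabla(\tilde D-\tau t)|\lesssim r_Qa_Q\qquad\text{on }W_Q .
\]
Hence $t|\nabla b|\lesssim a_Q$ on $W_Q$. By Cauchy-Schwarz, $a_Q^2\lesssim\sum_{Q'\subset Q}\alpha_{Q'}^2(r_{Q'}/r_Q)^d$. Therefore $\sum_{Q\subset R}a_Q^2|Q|\lesssim\sum_{Q'\subset R}\alpha_{Q'}^2|Q'|\lesssim|R|$, which proves the claim.

\step2 The flattened medium is DKP in law.\\
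The formula $\tilde\xi(f)=\xi\big((f|\det\nabla\rho|^{-1/2})\circ\rho^{-1}\big)$ defines a white noise on $\R^d_+$. Our parameters are pairs $m=(b,\Phi)$. Here $b\in[1/C,C]$, and $\Phi$ is a $C$-bi-Lipschitz $C^1$ map on $\overline B(0,\frac14)$ with $\Phi(0)=0$. The distance is $|b-b'|+\|\nabla\Phi-\nabla\Phi'\|_\infty$. For $X=(x,t)$, put $l=\e(bt)bt$, $J=\nabla\Phi(0)$, and
\begin{gather*}
g(m,X)=\frac{\eta(bt)}{l^{d/2}}\int_{B(X,t/4)}\psi\Big(\frac tl\,\Phi\big(\tfrac{Y-X}t\big)\Big)\big|\det\nabla\Phi\big(\tfrac{Y-X}t\big)\big|^{\frac12}\,\tilde\xi(dY),\\
\cA(m,X)=|\det J|\;J^{-1}\ba(g(m,X))J^{-T}.
\end{gather*}
Conditions (a) and (b) of Definition~\ref{d:law} are immediate. The kernel is supported in $\{|Y-X|\lesssim l\}$, and $|\Phi(z)-\Phi'(z)|\le|z|\dist(m,m')$. With \eqref{e:mono}, this shows that the kernel is a Lipschitz function of $m$ with values in $L^2$, uniformly in $X$. This gives (c). Finally, let
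\[
P(X)=\Big(b(X),\ z\mapsto\frac{\rho(X+tz)-\rho(X)}t\Big).
\]
Then $|\nabla P|(X)\lesssim|\nabla b(X)|+\sup_{B(X,t/3)}|\nabla^2\rho|$, so (d) holds by Step 1.

On $U_F$, the field $\cA(P(X),X)$ is exactly the pull-back of $A$ by $\rho$. Theorem~\ref{t:ann}, \eqref{e:DJK} and Jensen's inequality give $\E\omega^X_{U_F}(F)\ge c$, with $X$ as in \eqref{e:DJK}. Since $\rho(U_F)\subset\Omega$, the maximum principle and Harnack's inequality give $\E\omega^{X_\Delta}(E)\ge c$. By \eqref{e:pole}, $\mu(E)\gtrsim\mu(\Delta)$. This proves \eqref{e:mean}.

\step3 Proof of the positive part of (i), and of (iii).\\
If \eqref{e:crit} holds, Theorem~\ref{t:dich} and \eqref{e:mean} give $\omega\in A_\infty(\sigma)$ almost surely.

If $s=\eta^2\e^d$ is constant, then $\Sigma(r)=s\log(1/r)$. Cover $\po$ by balls of radius $r$ with bounded overlap. By doubling and \eqref{e:mom},
\[
\E\int M(\Delta(x,r))\,d\omega(x)\le Cr^{-Cs},\qquad\E\int M(\Delta(x,r))^{-1/2}\,d\omega(x)\le Cr^{cs}.
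\]
By Markov's inequality and Borel-Cantelli, almost surely and for $\omega$-almost every $x$, we have $r^{-cs}\le M(\Delta(x,r))\le r^{-2Cs}$ for all small dyadic $r$. By \eqref{e:mean}, $\log\mu(\Delta(x,r))/\log r\to N$ outside a $\mu$-null set, and this set is almost surely $\omega$-null. This proves (iii).

\step4 Necessity of uniform rectifiability.\\
Suppose that $\omega\in A_\infty(\sigma)$ with positive probability. By (ii), \eqref{e:crit} holds. So $\eta_0:=\eta(0+)$ vanishes, or $\e(0+)=0$. We show that $\Omega$ has exterior corkscrew points, which implies uniform rectifiability \cite{DJ}.

If not, there are $x_j\in\po$ and $r_j\to0$ such that, with $\Omega_j=(\Omega-x_j)/r_j$, the set $B(0,1)\setminus\overline{\Omega_j}$ contains no ball of radius $1/j$. We use the compactness of uniform domains with Ahlfors regular boundary \cite{HMMTZ}. Along a subsequence, $\overline{\Omega_j}$ and $\po_j$ converge locally in Hausdorff distance to $\overline{\Omega_\infty}$ and $\po_\infty$. The domain $\Omega_\infty$ is uniform, with unbounded Ahlfors regular boundary. The surface measures converge weakly to a measure comparable to $\mathcal H^N|_{\po_\infty}$.

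Let $A_j=A(x_j+r_j\cdot)$, and let $\bar A$ be the homogenized matrix of \eqref{e:stat} with amplitude $\eta_0$. Fix an open $V\Subset\Omega_\infty$, and cover it by a grid of cubes of side $1/n$. Define $A_j^n$ by replacing $\eta$ with $\eta_0$, and freezing $\ell$ at the center of each cube. As $j\to\infty$, $A_j^n$ H-converges to $\bar A$ in probability. By \eqref{e:mono}, $\limsup_j\E\int_V|A_j-A_j^n|\le C_V/n$. H-convergence is metrizable, and by Meyers' inequality it is unaffected by perturbations that tend to zero in $L^1$. Diagonal extraction gives a subsequence along which, almost surely, $A_j$ H-converges to $\bar A$ locally in $\Omega_\infty$.

Fix a realization for which this convergence holds and $\omega\in A_\infty(\sigma)$. By the reverse H\"older inequality and (F1), there are $C_*,\gamma<\infty$, independent of $j$, such that
\[
\omega_j^{X_\Delta}(f)\le C_*\Big(r^{-N}\int f^\gamma\,d\sigma_j\Big)^{1/\gamma}
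\]
for all $\Delta=\Delta(x,r)\subset\po_j$ and all Lipschitz $f\ge0$ supported in $B(x,r)$. By (F2), the solutions $X\mapsto\omega_j^X(f)$ are uniformly H\"older up to the boundary. So they converge to the unique bounded $\bar A$-solution in $\Omega_\infty$ with data $f$. The inequality passes to the limit, and the elliptic measure of $\bar A$ in $\Omega_\infty$ is $A_\infty$.

After a linear change of variables, this is harmonic measure. By \cite[Theorem~1.2]{AHMNT} (see also \cite{MT} for $d=2$), $\Omega_\infty$ is chord-arc. Hence $B(0,1)\setminus\overline{\Omega_\infty}$ contains a ball. The concentric ball of half the radius avoids $\overline{\Omega_j}$ for large $j$, a contradiction.\qed

\end{document}
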